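\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{expos}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sone}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sn}{sn}
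\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{\bf Chow rings of compact Lie groups and of non-split classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compact connected Lie group $K$ is the group of real points of an anisotropic algebraic group $G$. We prove that for simply connected $K$, the type $\mr{E}_8$ included, the real cycle class map identifies the mod $2$ Chow ring of $G$ with $H^*(K,\FF_2)$, and we determine the integral Chow ring. For arbitrary $K$ we prove that every mod $2$ homology class is algebraic. Over any field of characteristic not $2$ we compute the integral Chow rings of the special orthogonal groups of all quadratic forms, of the isometry groups of all hermitian forms over quadratic extensions and quaternion algebras, and of the spin groups of isotropic forms and of Pfister neighbours.
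\end{abstract}

\tableofcontents

\section{Introduction}

The Chow ring $\CH^*(G)$ of the variety underlying a linear algebraic group $G$ is the algebraic counterpart of the cohomology of a Lie group. For split $G$, Grothendieck \cite{Gr58} presented it as a quotient of $\CH^*(G/B)$. Kac \cite{Kac85} determined it modulo every prime and embedded it, with the degrees doubled, into the cohomology of the compact form. This computation underlies the $J$-invariant of \cite{PSZ08}. The split group sees only a small part of the topology: for $\mr{E}_8$ the mod $2$ Chow ring has dimension $2^7$, and the mod $2$ cohomology has dimension $2^{15}$.

Ananyevskiy and Geldhauser \cite{AG24} extended Kac's computation to quasi-split simple groups. Their argument, like Grothendieck's, starts from a Borel subgroup, and much less is known when there is none. The main result of this kind is due to Karpenko and Merkurjev \cite{KM18}, who computed $\CH^*(\mr{SL}_1(D))$ for a division algebra $D$ of prime degree; see also Shinder's work \cite{Sh12} on the motives of such groups.

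Here we go to the opposite end from quasi-split groups, namely to the anisotropic real groups of all types. Put $\Ch^*:=\CH^*\otimes\FF_2$, and write $H^*$ for singular cohomology with coefficients in $\FF_2$. For a smooth real variety $X$, Borel and Haefliger \cite{BH61} defined a cycle class map $\cl\colon\Ch^i(X)\to H^i(X(\R))$, which in general is neither injective nor surjective. Our first theorem says that the compact form sees all of the mod $2$ topology.

\begin{maintheorem}\label{thm:compact}
Let $G$ be a connected linear algebraic group over $\R$ such that $K:=G(\R)$ is compact.
\begin{enumerate}
\item The map $\cl\colon\Ch^*(G)\to H^*(K)$ is surjective.
\item Suppose that $K$ is simply connected. Then $\cl$ is an isomorphism of Hopf algebras, and $\Ch^*(G)\to\Ch^*(G_F)$ is surjective for every field extension $F/\R$. Together with extension of scalars, $\cl$ gives an isomorphism of non-unital graded rings
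\[
\CH^{>0}(G)\xrightarrow{\ \simeq\ } H^{>0}(K)\times \CH^{>0}(G_\CC)[\tfrac12].
\]
\end{enumerate}
\end{maintheorem}

Both factors on the right are known, see \cite{MT91,KN07}. For instance, the compact group of type $\mr{E}_8$ has
\[
\Ch^*(G)\cong\FF_2[x_3,x_5,x_9,x_{15}]/(x_3^{16},x_5^8,x_9^4,x_{15}^4)\otimes\Lambda(x_{17},x_{23},x_{27},x_{29}),\qquad \deg x_i=i.
\]
In the situation of part (2), extension of scalars to $\CC$ becomes the squaring map of $H^*(K)$, so Kac's ring at the prime $2$ is the Frobenius image of the Chow ring of the compact form. Some hypothesis on $\pi_1(K)$ is necessary for injectivity, see Remark~\ref{rem:PU4}.

For classical groups our methods work over an arbitrary field and for an arbitrary Witt index. Put
\[
\mc{E}_m:=\FF_2[e_1,\ldots,e_m]/(e_i^2-e_{2i}),\qquad \deg e_i=i,\quad e_j:=0\ \text{for } j>m.
\]

\begin{maintheorem}\label{thm:classical}
Let $k$ be a field of characteristic not $2$. In the table below $q$ is a quadratic form and $h$ is a hermitian form with respect to the canonical involution, in each case non-degenerate of rank $n\ge1$ and Witt index $w$. For the spin groups assume $n\ge3$.
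\begin{center}
\def\arraystretch{1.4}
\begin{tabular}{l|l|l}
$G$ & form & $\Ch^*(G)$\\ \hline
$\SO(q)$ & arbitrary & $\mc{E}_{n-w-1}$\\ \hline
$\UU(h)$ & over a quadratic field extension & $\Lambda(e_1,e_3,\ldots,e_{2(n-w)-1})$\\
$\SU(h)$ & over a quadratic field extension & $\Lambda(e_3,e_5,\ldots,e_{2(n-w)-1})$\\
$\Sp(h)$ & over a quaternion division algebra & $\Lambda(e_3,e_7,\ldots,e_{4(n-w)-1})$\\ \hline
$\Spin(q)$ & isotropic & $\mc{E}_{n-w-1}/(e_1)$\\
$\Spin(q)$ & anisotropic neighbour of an $s$-fold Pfister form & $\mc{E}_{n-1}/(e_1)\otimes\Lambda(z_{2^s-1})$
\end{tabular}
\end{center}
In all these cases $\Ch^*(G)$ is as listed, $2\,\CH^{>0}(G)=0$, and $\CH^*(G)\to\CH^*(G_F)$ is surjective for every field extension $F/k$.
\end{maintheorem}

For split and quasi-split groups the table agrees with \cite{Kac85} and \cite[Theorem~1]{AG24}, and $\Sp(h)$ with $n=1$ is the case $p=2$ of \cite{KM18}. For $K=\SO(n)$, Theorem~\ref{thm:compact}(1) also follows from the classical description of the homology by products of reflections. We do not treat spin groups of anisotropic forms other than Pfister neighbours.

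\medskip
\textbf{Outline of the proof.} Call a variety \emph{constant} if its mod $2$ Chow ring acquires no new elements under field extensions. This is Totaro's weak Chow K\"unneth property \cite{To16}. Decomposing the diagonal, as is done in \cite{KM18} for $\mr{SL}_1(D)$, we show that $\cl$ is bijective for a constant compact group (Proposition~\ref{prop:duality}). So the task is to prove constancy. In conormed and isotropic Chow theories \cite{AG24,Vi22} one divides by the cycles coming from fields over which the group becomes more isotropic. For a constant compact group these cycles are already zero.

\textbf{Classical groups.} Taking graphs embeds $\SO(q)$ as an open subset in the maximal orthogonal Grassmannian of $q\perp-q$. This embedding is familiar from the doubling method of Piatetski-Shapiro and Rallis. The Grassmannian is split whatever $q$ is, and it replaces $G/B$. Unitary and symplectic groups reduce to $\SO(q)$ by Jacobson's theorem. For $\Spin(q)$ we use an auxiliary family of affine Pfister quadrics.

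\textbf{The group $\mr{E}_8$.} This is the main case. By a theorem of Rost, the compact group splits over the function field of a quadric of dimension $30$. The boundary case of Vishik's descent theorem \cite{Vi07} shows that classes of codimension at most $15$ descend to $\R$, and $15$ is exactly the degree of the last generator in Kac's table. Steenrod operations then make all of $H^*(K)$ algebraic. It remains to rule out new classes over larger fields. We construct eight derivations of $\Ch^*(G_F)$ from Bott's generating variety for the loop space, and a Hopf subalgebra by Weil transfer from $\CC$. If new classes existed, a suitably chosen one would have codimension at most $120$ by the first construction and at least $121$ by the second.

\textbf{The remaining groups.} Constancy passes to subgroups whose cohomology is a quotient of that of the ambient group, which covers $\mr{G}_2$, $\mr{F}_4$, $\mr{E}_6$ and $\mr{E}_7$. Finally, for a general $K$ we reduce Theorem~\ref{thm:compact}(1) to detecting powers of classes of degree one, and we detect them by rational maps from projective spaces.

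\medskip
\textbf{Notation.}
\begin{itemize}\itemsep0pt
\item The base field $k$ has characteristic not $2$. Varieties are quasi-projective, and a point of a variety need not be closed.
\item A \emph{compact group} is a connected linear algebraic group over $\R$ with compact real locus. Its unit is $e$, and $\Sone$ is the circle group $x^2+y^2=1$.
\item $\Lambda(\ldots)$ is an exterior algebra over $\FF_2$, with subscripts indicating degrees. The pushforward for a finite field extension is $\cor$, and $v_2$ is the $2$-adic valuation.
\item The results that we quote on cycle maps, Hopf algebras and $\mr{E}_8$ are stated in Appendix~\ref{sec:appendix}.
\end{itemize}

\section{Chow rings of classical groups over an arbitrary field}

This part sets up the formalism of constant varieties and proves Theorem~\ref{thm:classical}, which is the union of Theorems~\ref{thm:SO}, \ref{thm:U} and~\ref{thm:Spin}.

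\subsection{Constant varieties}

We show here that a constant variety without points of odd degree at infinity satisfies Poincar\'e duality, and that over $\R$ its Chow ring is the cohomology of its real locus.

\begin{definition}
A smooth $k$-variety $X$ is \emph{constant} if $\Ch^*(X)\to\Ch^*(X_F)$ is surjective for all field extensions $F/k$. An \emph{even compactification} of $X$ is an open embedding into a projective, possibly singular, variety $\bar X$ such that all closed points of $\bar X\setminus X$ have even degree.
\end{definition}

A compact group has an even compactification. Indeed, it lies in some $\mr{O}(N)$, hence in the quadric $\sum x_{ij}^2=N$, so its closure in $\PP^{N^2}$ has no real points at infinity.

The next lemma is standard. It holds for Chow groups with any ring of coefficients.

\begin{lemma}\label{lem:fibration}
\begin{enumerate}
\item Let $f\colon W\to S$ be a smooth morphism of smooth varieties. A submodule $A\subseteq\CH^*(W)$ that surjects onto $\CH^*(W_s)$ for every $s\in S$ generates $\CH^*(W)$ over $\CH^*(S)$.
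\item Let $S$ be a variety and $Y$ a smooth variety such that $\CH^*(Y)\to\CH^*(Y_{k(s)})$ is surjective for every $s\in S$. Then $\CH_*(S)\otimes\CH_*(Y)\to\CH_*(S\times Y)$ is surjective.
\end{enumerate}
In particular, a product of constant varieties is constant.
\end{lemma}
\begin{proof}
For (1) we show by Noetherian induction on closed subsets $S'\subseteq S$ that $\CH_*(W_{S'})$ is spanned by the classes $a\cap f^*\sigma$ with $a\in A$ and $\sigma\in\CH_*(S')$. A given class agrees with a combination of these over the generic points of $S'$, hence over a dense open subset. The localization sequence then replaces $S'$ by a smaller subset. The proof of (2) is the same.
\end{proof}

\begin{lemma}\label{lem:integral}
Let $X\subseteq\bar X$ be an even compactification of a smooth variety. Let $Y$ be a smooth variety such that $\Ch^*(Y)\to\Ch^*(Y_{k(x)})$ is surjective for every $x\in\bar X\setminus X$. Then the pushforward $\Ch_*(\bar X\times Y)\to\Ch_*(Y)$ factors through a $\Ch^*(Y)$-linear map
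\[
\textstyle\int_X\colon\Ch^*(X\times Y)\to\Ch^{*-\dim X}(Y).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fibration}(2), the group $\Ch_*((\bar X\setminus X)\times Y)$ is spanned by external products. Their pushforwards to $Y$ vanish, since zero-cycles on $\bar X\setminus X$ have even degree. Now apply the localization sequence and the projection formula.
\end{proof}

For $Y=\operatorname{Spec}k$ we denote this map by $\deg$. Being induced by a proper pushforward, $\int_X$ commutes with restriction to rational points of $Y$, and with those extensions of scalars after which it is still defined.

\begin{proposition}\label{prop:duality}
Let $X$ be a connected constant variety with an even compactification.
\begin{enumerate}
\item The space $\Ch^*(X)$ is finite-dimensional, the pairing $(a,b)\mapsto\deg(ab)$ on it is non-degenerate, and $\Ch^*(X)\otimes\Ch^*(X)\to\Ch^*(X\times X)$ is bijective.
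\item If $k=\R$, then $\cl\colon\Ch^*(X)\to H^*(X(\R))$ is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:fibration}(2) the class of the diagonal has the form $\sum a_i\times b_i$. For $\alpha\in\Ch^*(X)$ we get $\Delta_*\alpha=\sum \alpha a_i\times b_i$. The diagonal is closed in $\bar X\times X$, so
\[
\textstyle\alpha=\int_X\Delta_*\alpha=\sum\deg(\alpha a_i)\,b_i .
\]
This gives finite dimension and non-degeneracy. The K\"unneth map is surjective by Lemma~\ref{lem:fibration}(2). It is injective by non-degeneracy, since $\int_X(c\times1)(a\times b)=\deg(ca)\,b$.

If $k=\R$, then $X(\R)=\bar X(\R)$ is a closed manifold and $\deg\alpha=\langle\cl\alpha,[X(\R)]\rangle$. Hence $\cl$ is injective. The diagonal of $X(\R)$ has class $\sum\cl a_i\times\cl b_i$, so the classes $\cl b_i$ span $H^*(X(\R))$.
\end{proof}

\subsection{Special orthogonal groups}

Let $(V,q)$ be a non-degenerate quadratic space of dimension $n$ and Witt index $w$. Let $Y$ be the component containing the diagonal in the variety of maximal totally isotropic subspaces of the hyperbolic space $(V\oplus V,q\perp-q)$, and let $E$ be the tautological bundle on $Y$. For $1\le i\le n-1$ let $e_i\in\CH^i(Y)$ be the class of the locus of subspaces that meet a fixed totally isotropic subspace of dimension $n-i$ non-trivially. Put $e_i:=0$ for $i\ge n$. By \cite[Theorem~86.12, Propositions~86.13 and~86.16]{EKM08}, the square-free monomials in $e_1,\ldots,e_{n-1}$ form a $\Z$-basis of $\CH^*(Y)$, and
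\[
c_i(E)=(-1)^i2e_i,\qquad e_i^2-2e_{i-1}e_{i+1}+2e_{i-2}e_{i+2}-\ldots+(-1)^ie_{2i}=0 .
\]
Sending an isometry to its graph identifies $\SO(q)$ with the open set of subspaces in $Y$ that meet $0\oplus V$ trivially. We keep the names $e_i$ for the restricted classes. If $q$ is anisotropic, then $Y$ is an even compactification of $\SO(q)$ by Springer's theorem, because $q$ is isotropic at every boundary point.

The algebra $\mc{E}_m$ is a tensor product of truncated polynomial algebras on the $e_i$ with $i$ odd. In particular, each of its non-zero ideals contains $e_1e_2\cdots e_m$.

\begin{theorem}\label{thm:SO}
The ring $\CH^*(\SO(q))$ is generated by the $e_i$, these satisfy $2e_i=0$, and $\Ch^*(\SO(q))\cong\mc{E}_{n-w-1}$. In particular, $\CH^*(\SO(q))\to\CH^*(\SO(q)_F)$ is surjective for all $F/k$.
\end{theorem}
\begin{proof}
Restriction from $Y$ is surjective. The bundle $E$ is trivial on $\SO(q)$, so $2e_i=0$ and $e_i^2=e_{2i}$ there. If $n-i\le w$, the subspace defining $e_i$ can be chosen inside $0\oplus V$, and then $e_i$ vanishes on $\SO(q)$. Thus $\Ch^*(\SO(q))$ is a quotient of $\mc{E}_m$ for $m:=n-w-1$. It remains to show that $e_1\cdots e_m\neq0$ in it.

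Over $k(t_1,\ldots,t_w)$ the form $q$ contains the anisotropic subform $q':=q_{\mr{an}}\perp\langle t_1,\ldots,t_w\rangle$ of dimension $m+1$. Let $Y'$ be the variety attached to $q'$. Adding the diagonal of the orthogonal complement of $q'$ gives a map $Y'\to Y$ extending the inclusion $\SO(q')\le\SO(q)$. It pulls $E$ back to the sum of the tautological bundle and a trivial bundle. As $\CH^*(Y')$ is torsion-free, it pulls $e_i$ back to $e_i$. The product $e_1\cdots e_m$ has odd degree on $Y'$, and $Y'$ is an even compactification. So this product is non-zero on $\SO(q')$.
\end{proof}

\subsection{Unitary and symplectic groups}

Let $D$ be a quadratic field extension or a quaternion division algebra over $k$, and put $d:=\dim_kD$. Let $h$ be a non-degenerate hermitian form over $D$ of rank $n$ and Witt index $w$. In this section $\UU(h)$ denotes its isometry group in both cases, so that $\UU(h)=\Sp(h)$ for $d=4$. The trace form $q(v):=h(v,v)$ has dimension $dn$ and Witt index $dw$, and by Jacobson's theorem it determines $h$ up to isometry \cite[Chapter~10, \S1]{Sch85}. We restrict the classes $e_i$ along $\UU(h)\le\SO(q)$.

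\begin{theorem}\label{thm:U}
The map $\CH^*(\SO(q))\to\CH^*(\UU(h)_F)$ is surjective for all $F/k$, and
\[
\Ch^*(\UU(h))\cong\Lambda(e_{d-1},e_{2d-1},\ldots,e_{(n-w)d-1}).
\]
For $d=2$ the same holds for $\SU(h)$, with the generator $e_1$ omitted.
\end{theorem}
\begin{proof}
\emph{Surjectivity.} Chow groups do not change under purely transcendental extensions, so we may assume that $k$ is infinite. The generic fibre of $\SO(q)\to\SO(q)/\UU(h)$ is the torsor of a hermitian form with trace form $q$, and it is trivial by Jacobson's theorem. After translating by a general rational point of $\SO(q)$, we find a neighbourhood $O$ of the base point whose preimage is $O\times\UU(h)$. Hence $\CH^*(\SO(q)_F)\to\CH^*(\UU(h)_F)$ is surjective, and Theorem~\ref{thm:SO} gives the first claim. In particular, $\UU(h)$ is constant.

\emph{Anisotropic forms.} Let $Y_h\subseteq Y$ be the variety of maximal totally isotropic $D$-submodules for $h\perp-h$. It is an even compactification of $\UU(h)=Y_h\cap\SO(q)$. By Proposition~\ref{prop:duality}(1), a polynomial in the $e_i$ vanishes in $\Ch^*(\UU(h))$ if and only if its products with all monomials in the $e_i$ have even degree on $Y_h$.

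Over an algebraic closure, $Y_h$ is the Grassmannian $\mr{Gr}(n,2n)$ if $d=2$ and the Lagrangian Grassmannian $\mr{LG}(2n,4n)$ if $d=4$. The bundle $E$ restricts to $\mc{S}\oplus\mc{Q}^\vee$ and $\mc{S}\oplus\mc{S}$ respectively, where $\mc{S}$ and $\mc{Q}$ are the tautological sub- and quotient bundles. Since $2e_i=\pm c_i(E)$, the degrees in question depend only on $d$ and $n$. So the relations among the $e_i$ can be computed for the positive definite form over $\R$. There Proposition~\ref{prop:duality}(2) identifies the Chow ring with $H^*(\UU(n))$ or $H^*(\Sp(n))$, an exterior algebra with one generator in each of the degrees $d-1,2d-1,\ldots,nd-1$. As the $e_i$ generate, the ring is $\Lambda(e_{d-1},\ldots,e_{nd-1})$.

\emph{Arbitrary forms.} The form $h$ is a member of the family $\langle t_1,\ldots,t_n\rangle$ over $\Gm^n$, whose generic member is anisotropic. The classes $e_i$ are defined on the corresponding smooth family of groups. By specialization \cite[\S20.3]{Fu98} they satisfy on $\UU(h)$ all the relations found above. Moreover $e_i=0$ for $i\ge d(n-w)$ by Theorem~\ref{thm:SO}. So $\Ch^*(\UU(h))$ is a quotient of $\Lambda(e_{d-1},\ldots,e_{(n-w)d-1})$. Restriction to the group of the anisotropic subform $h_{\mr{an}}\perp\langle t_1,\ldots,t_w\rangle$ over $k(t_1,\ldots,t_w)$, which has rank $n-w$, shows that there are no further relations.

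\emph{The group $\SU(h)$.} As a variety, $\UU(h)\cong\SU(h)\times\UU(\langle1\rangle)$. So restriction to $\SU(h)$ is surjective over every field, and it kills $e_1$ because $\Pic\SU(h)=0$. On the other hand, Lemma~\ref{lem:fibration}(2) gives $\dim\Ch^*(\UU(h))\le2\dim\Ch^*(\SU(h))$. Hence the kernel is $(e_1)$.
\end{proof}

\subsection{Spin groups}

Let $q$ have dimension $n\ge3$, and let $\Gamma$ be its special Clifford group. It is a $\Gm$-torsor over $\SO(q)$, and $\Spin(q)$ is the kernel of the spinor norm $\sn\colon\Gamma\to\Gm$. For a field $F$ the group $\sn(\Gamma(F))$ consists of the products of an even number of non-zero values of $q_F$. We need two facts about Pfister forms.

\begin{lemma}\label{lem:Pfister}
Let $\pi$ be an $s$-fold Pfister form over a field $F$, with $s\ge2$.
\begin{enumerate}
\item If $q$ is a neighbour of $\pi$, then $\sn(\Gamma(F))$ is the group of non-zero values of $\pi$.
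\item If the affine quadric $A=\{\pi=a\}$, $a\in F^\times$, has a rational point $o$, then $\CH^*(A)$ is spanned by $1$ and $[o]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $q$ is isotropic, both groups equal $F^\times$. Let $q$ be anisotropic, and scale it to be a subform of $\pi$. Then spinor norms are values of $\pi$. Conversely, if $a\ne0$ is a value of $\pi$, then $a\pi\cong\pi$. So $q$ and $aq$ are subforms of $\pi$ of more than half its dimension. They share a non-zero vector, and hence $a$ is a quotient of two values of $q$.

(2) If $\pi$ is hyperbolic, then $A$ is an affine bundle over a punctured affine space and $\CH^*(A)=\Z$. In general, the tangent hyperplane at $o$ cuts out in $A$ the affine cone with vertex $o$ over the projective quadric $X$ of the subform $o^\perp\subset\pi$. The complement of this cone is open in an affine space. So $\CH^*(A)$ is spanned by $1$, $[o]$ and the image of the pushforward $\CH_*(X\times A)\to\CH_*(A)$. The form $\pi$ is hyperbolic at every point of $X$. By Lemma~\ref{lem:fibration}(2) we get $\CH^*(X\times A)=\CH^*(X)\times1$, and this pushes forward into $\CH^0(A)$.
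\end{proof}

\begin{theorem}\label{thm:Spin}
\begin{enumerate}
\item If $q$ is isotropic, then $\CH^*(\Spin(q))\cong\CH^*(\SO(q))/(e_1)$.
\item If $q$ is an anisotropic neighbour of an $s$-fold Pfister form $\pi$, then $\CH^*(\Spin(q))\to\CH^*(\Spin(q)_F)$ is surjective for all $F/k$, one has $2\,\CH^{>0}(\Spin(q))=0$, and
\[
\Ch^*(\Spin(q))\cong\mc{E}_{n-1}/(e_1)\otimes\Lambda(z_{2^s-1}).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
The ring $\CH^*(\Gamma)$ is the quotient of $\CH^*(\SO(q))$ by one divisor class, and $\Pic\Spin(q)=0$. If $q$ is isotropic, a hyperbolic plane provides a section of $\sn$, so $\Gamma\cong\Spin(q)\times\Gm$ as varieties. This proves (1).

For (2), let $P$ be the space of $\pi$ and put
\[
W:=\{(g,x)\in\Gamma\times P\mid \sn(g)=\pi(x)\}.
\]
The fibres of $W\to\Gamma$ are affine quadrics, and they have rational points by Lemma~\ref{lem:Pfister}(1). Take the closure of a rational section in the smooth projective quadric bundle $\{\pi(x)=\sn(g)t^2\}$ over $\Gamma$. Its class restricts on every fibre to a zero-cycle of degree one, which is the class of any rational point. Let $z\in\CH^{2^s-1}(W)$ be its restriction to $W$. By Lemmas~\ref{lem:Pfister}(2) and~\ref{lem:fibration}(1) and Theorem~\ref{thm:SO}, the classes $1$ and $z$ generate $\CH^*(W_F)$ over $\CH^*(\SO(q))$ for every $F/k$.

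The other projection $W\to\{\pi\ne0\}$ is a $\Spin(q)$-torsor. It is trivial over a dense open set by Lemma~\ref{lem:Pfister}(1). This set has a rational point, because a field with an anisotropic form of dimension at least $3$ is infinite. Restriction to the fibre over that point is surjective over every field. The fibre is a coset $g_0\Spin(q)$, and translation by $g_0$ induces an automorphism of $\CH^*(\SO(q))$. We conclude that $1$ and the restriction of $z$ generate $\CH^*(\Spin(q)_F)$ over $\CH^*(\SO(q))$ for every $F$. This proves the first claim.

Let $L/k$ be a quadratic extension making $q$ isotropic. By (1) we have $z_L=r_L$ for a class $r$ coming from $\SO(q)$. Hence $2z=\cor(z_L)=2r=0$, which proves the second claim.

Put $R:=\mc{E}_{n-1}/(e_1)$. Its socle is spanned by an element $\omega$ of degree $\binom n2-(2^s-1)$. The normalization of $Y$ in the function field of $\Spin(q)$ is an even compactification, so $\Ch^*(\Spin(q))$ is non-zero in degree $\binom n2$. Therefore $\omega z\ne0$. Suppose that $a+bz=0$ is a homogeneous relation with $a,b\in R$. If $b\neq0$, we multiply by an element $b'$ with $bb'=\omega$ and get $\omega z=0$, as $ab'=0$ for degree reasons. If $b=0\neq a$, then $\omega$ maps to zero. Both are impossible, so $1,z$ is a basis of $\Ch^*(\Spin(q))$ over $R$.

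By Proposition~\ref{prop:duality}(1), the ring $\Ch^*(\Spin(q))$ is a Hopf algebra. It is generated in odd degrees. By Borel's theorem (\ref{exp:Hopf}) it is a tensor product of algebras $\FF_2[y_j]/(y_j^{2^{k_j}})$ with $d_j:=\deg y_j$ odd. The Poincar\'e polynomial $\prod_j\prod_{l<k_j}(1+t^{2^ld_j})$ of such an algebra determines the pairs $(d_j,k_j)$. So the ring is isomorphic to $R\otimes\Lambda(z_{2^s-1})$.
\end{proof}

\section{Chow ring of a compact group}

This part proves Theorem~\ref{thm:compact}. The sum of $n$ squares is a Pfister neighbour, so the compact groups $\Sone$, $\SU(n)$, $\Sp(n)$ and $\Spin(n)$ are constant by Theorem~\ref{thm:classical}. Sections~\ref{sec:descent}--\ref{sec:E8constant} deal with $\mr{E}_8$, and the last two sections deduce the general statement.

\subsection{Descent from the function field of a quadric}\label{sec:descent}

The lemma below is a form of Vishik's theorem \cite{Vi07}; see also \cite{Fi13}. We need the boundary case $m=d$, where the rational point is essential, and so we give the proof. It follows Karpenko's method \cite{Ka13}. We write $\mr{S}=\sum\mr{S}^j$ for the total Steenrod operation on $\Ch^*$ \cite[\S61]{EKM08}. In this section a bar denotes extension of scalars to an algebraic closure.

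\begin{lemma}\label{lem:descent}
Let $d=2^r-1$ with $r\ge1$, and let $Q$ be a smooth projective quadric of dimension $2d$ over $k$. Let $Y$ be a smooth geometrically connected variety with $\CH^*(\bar Y)$ torsion-free. Suppose that $m<d$, or that $m=d$ and $Y(k)\ne\emptyset$. Then $\Ch^m(Y)$ and $\Ch^m(Y_{k(Q)})$ have the same image in $\Ch^m(Y_{\bar k(Q)})=\Ch^m(\bar Y)$.
\end{lemma}
\begin{proof}
Extend a given class on $Y_{k(Q)}$ to $x\in\CH^m(Q\times Y)$. If $m=d$, choose $o\in Y(k)$ and subtract $x|_{Q\times o}\times1$. This does not change the class on $Y_{k(Q)}$, and it kills the K\"unneth component of $\bar x$ in $\CH^d(\bar Q)\otimes\CH^0(\bar Y)$. In both cases
\[
\bar x=\sum_{i<d}h^i\times y_i,\qquad y_i\in\CH^{m-i}(\bar Y),
\]
where $h$ is the hyperplane class. We have to descend $y_0$ modulo $2$.

Let $P\subset Q$ be a smooth linear section of dimension $d$. Modulo $2$ we have $c(T_P)=(1+h)^{d+2}=1+h$. The Riemann--Roch formula for $P\times Y\to Y$ therefore reads
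\[
\mr{S}\big(\pr_*(h^dx)\big)=\pr_*\big(h^d(1+h)^{-1}\,\mr{S}(x)\big),
\]
where $\pr\colon Q\times Y\to Y$ is the projection. The class $\pr_*(h^dx)$ has codimension $m-d\le0$, so the left side has no component in codimension $m$. Thus $\sum_{j=0}^d\pr_*(h^{2d-j}\mr{S}^j(x))=0$ in $\Ch^m(Y)$. Choose integral lifts $s_j$ of $\mr{S}^j(x)$, taking $s_d=x^2$ if $m=d$ and $s_d=0$ if $m<d$. Then
\[
\sum_{j=0}^d\pr_*(h^{2d-j}s_j)=2\gamma\qquad\text{for some }\gamma\in\CH^m(Y).
\]

We compute this sum over $\bar k$ modulo $4$. The term $j=d$ is $0$ or $2\sum_{i+l=d}y_iy_l$, and it is divisible by $4$ because $d$ is odd. For $j<d$ the class $h^{2d-j}$ is twice the class $l_j$ of a linear subspace of dimension $j$. From $\mr{S}(h^i)=h^i(1+h)^i$ we get
\[
\pr_*(l_j\bar s_j)\equiv\sum_i\binom{i}{j-i}\mr{S}^i(y_i)\pmod 2 .
\]
Since $\CH^*(\bar Y)$ is torsion-free, it follows that
\[
\bar\gamma\equiv\sum_i\ \sum_{a=0}^{d-1-i}\binom ia\,\mr{S}^i(y_i)\pmod2 .
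\]
Now $\mr{S}^i(y_i)=0$ unless $i\le m-i$. In that case $i\le d-1-i$, as $m\le d$ and $d$ is odd, so the inner sum of binomial coefficients is $2^i$. Hence $\bar\gamma\equiv y_0\pmod 2$.
\end{proof}

\subsection{Algebraic classes on the compact group of type $\mr{E}_8$}

In this section and the next, $G$ is the compact group of type $\mr{E}_8$ and $K=G(\R)$. We denote the multiplication of $G$ by $\mu$ and the inversion by $\iota$. Let $I:=\{3,5,9,15,17,23,27,29\}$ be the set of degrees of the generators $x_i$ of $H^*(K)$, see (\ref{exp:E8top}). We first show that all of $H^*(K)$ is algebraic. Then we construct the two kinds of cycles needed for constancy.

\begin{proposition}\label{prop:E8surj}
\begin{enumerate}
\item If $G_E$ is split by an extension of $E$ of odd degree, then $\Ch^*(G)\to\Ch^*(G_E)$ is surjective.
\item The map $\cl\colon\Ch^*(G)\to H^*(K)$ is surjective.
\end{enumerate}
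\end{proposition}
\begin{proof}
(1) Let $Q$ be the quadric of dimension $30$ defined by the sum of $32$ squares, and let $Y$ be the wonderful compactification of $G$. By (\ref{exp:E8arith}) and (\ref{exp:wonderful}), the group $G$ splits over $\R(Q)$, and $\CH^*(Y_{\R(Q)})=\CH^*(Y_\CC)$ is torsion-free. Lemma~\ref{lem:descent} with $d=15$ shows that $\Ch^m(Y)\to\Ch^m(Y_\CC)$ is surjective for $m\le15$. The same then holds for the open subset $G$. Since $\Ch^*(G_\CC)$ is generated in degrees at most $15$, the map $\Ch^*(G)\to\Ch^*(G_\CC)$ is surjective. The claim follows, because the Chow ring of a split group does not depend on the field and $\Ch^*$ injects under extensions of odd degree.

(2) By (\ref{exp:cl}) the composite of the surjection $\Ch^m(G)\to\Ch^m(G_\CC)$ with Kac's injection $\Ch^m(G_\CC)\to H^{2m}(K)$ is $a\mapsto\cl(a)^2$. So the image of $\cl$ in degree $m$ has dimension at least $\dim\Ch^m(G_\CC)$. For $m\le15$ this number equals $\dim H^m(K)$ by (\ref{exp:E8top}). Thus $x_3$ and $x_{15}$ are algebraic. Algebraic classes are stable under products and Steenrod squares, so all classes are algebraic.
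\end{proof}

\begin{lemma}\label{lem:B}
There is a graded subalgebra $\mc{B}\subseteq\Ch^*(G)$, concentrated in even degrees, with the following properties.
\begin{enumerate}
\item For homogeneous $b\in\mc{B}$ one has $\mu^*b=b\times1+\sum b'\times b''$ with $b'\in\mc{B}$ and $b''\in\mc{B}^{>0}$.
\item There are $b_0\in\mc{B}^{120}$ and $u\in\Ch_{120}(G)$ such that $u\cdot\iota^*b_0=[e]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be $G$ or $G\times G$. By Proposition~\ref{prop:E8surj}(1) and the K\"unneth formula for $G_\CC$, every class in $\Ch^*(W_\CC)$ is defined over $\R$. Hence $\cor\colon\Ch^*(W_\CC)\to\Ch^*(W)$ is zero. So the Weil transfer (\ref{exp:Weil}) induces ring homomorphisms $\mc{N}\colon\Ch^*(W_\CC)\to\Ch^{2*}(W)$, and they commute with pullbacks along $\mu$ and the projections. Put $\mc{B}:=\mc{N}(\Ch^*(G_\CC))$. Property (1) is inherited from the Hopf algebra $\Ch^*(G_\CC)$.

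The top class $y:=y_3^7y_5^3y_9y_{15}$ of $\Ch^*(G_\CC)$ has degree $60$. Put $b_0:=\mc{N}(y)$. Then $\cl(b_0)=\cl_\CC(y)|_K\ne0$. By Proposition~\ref{prop:E8surj}(2) and Poincar\'e duality on $K$, there is a class $u$ with $\deg(u\cdot\iota^*b_0)=1$. Finally, $\Ch_0(G)$ is spanned by $[e]$, see (\ref{exp:compact}).
\end{proof}

Let $T\le G$ be a maximal torus and $\lambda\colon\Sone\to T$ a coroot. Put
\[
X:=G/T\times\Sone,\qquad \phi\colon X\to G,\quad \phi(gT,t):=g\lambda(t)g^{-1}\lambda(t)^{-1}.
\]

\begin{lemma}\label{lem:Bott}
\begin{enumerate}
\item Each of the varieties $G$ and $X$ has a projective compactification such that $G$ splits over the residue field of every boundary point.
\item For each $i\in I$ there are $a_i\in\Ch^i(G)$ and $v_i\in\Ch_i(X)$ with $\deg(v_i\cdot\phi^*a_i)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (\ref{exp:E8arith}) it is enough that $G$ be isotropic at the boundary points. For $G$ take the wonderful compactification. The circle $\Sone$ is the complement of a complex point in $\PP^1$.

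For $G/T$, let $\mc{F}$ be the variety of Borel subgroups of $G_\CC$. Complex conjugation acts by $-1$ on the roots of $T$, so it takes a Borel subgroup containing $T_\CC$ to the opposite one. This identifies $G/T$ with the open subset of the Weil restriction $R_{\CC/\R}\mc{F}$ whose geometric points are the pairs of opposite Borel subgroups. A boundary point over a field $E$ gives a Galois-stable pair of Borel subgroups that are not opposite. The unipotent radical of their intersection is non-trivial and defined over $E$, so $G_E$ is isotropic.

(2) By the above, $X(\R)=\mc{F}(\CC)\times S^1$. All its homology is algebraic, as the Weil restrictions of the Schubert varieties give a basis of $H_*(\mc{F}(\CC))$. Choose $a_i$ with $\cl a_i=x_i$. It remains to prove that $\phi^*x_i\ne0$.

The algebra $H^*(K)$ is a tensor product of algebras $\FF_2[x]/(x^{2^l})$ with $x$ of odd degree. So the Eilenberg--Moore spectral sequence $\operatorname{Tor}_{H^*(K)}(\FF_2,\FF_2)\Rightarrow H^*(\Omega K)$ lies in even total degrees and degenerates. Its edge map is the cohomology suspension, and therefore the suspension $\xi_i\in H^{i-1}(\Omega K)$ of $x_i$ is non-zero.

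On real points, $\phi$ is adjoint to Bott's map $\beta\colon K/T(\R)\to\Omega K$. The K\"unneth component of $\phi^*x_i$ in $H^{i-1}\otimes H^1(S^1)$ is $\beta^*\xi_i$. The class $\xi_i$ is primitive, so it vanishes on decomposable elements of the Pontryagin ring. This ring is generated by the image of $\beta_*$, see (\ref{exp:E8top}). Hence $\beta^*\xi_i\neq0$.
\end{proof}

\subsection{The compact group of type $\mr{E}_8$ is constant}\label{sec:E8constant}

We now play the cycles of Lemmas~\ref{lem:B} and~\ref{lem:Bott} against each other. The argument rests on the equality
\[
\textstyle120+\sum_{i\in I}i=120+128=248=\dim G.
\]

\begin{theorem}\label{thm:E8}
The compact group $G$ of type $\mr{E}_8$ is constant.
\end{theorem}
\begin{proof}
Let $F/\R$ be a field extension, and let $M$ be the cokernel of $\Ch^*(G)\to\Ch^*(G_F)$. It is a graded $\Ch^*(G)$-module concentrated in degrees $1,\ldots,248$. We must show that $M=0$. By Proposition~\ref{prop:E8surj}(1) we may assume that no extension of $F$ of odd degree splits $G$. Then the compactifications of Lemma~\ref{lem:Bott}(1) are even, both over $\R$ and over $F$. By Proposition~\ref{prop:E8surj}(1) again, Lemma~\ref{lem:integral} applies to them with $Y=G$. So over both fields we have maps
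\[
\textstyle\int_G\colon\Ch^*(G\times G)\to\Ch^*(G),\qquad\int_X\colon\Ch^*(X\times G)\to\Ch^*(G),
\]
which integrate over the first factor.

\emph{Step 1: derivations.} Let $\psi\colon X\times G\to G$ be given by $\psi(x,g)=\phi(x)g$. For a class $\alpha$ on $G$ or on $G_F$ put $\theta(\alpha):=\psi^*\alpha-1\times\alpha$. This class vanishes on $G/T\times\{1\}\times G$. Since $\Sone$ is open in $\PP^1$, the projective bundle formula shows that $\theta(\alpha)$ is a multiple of the class of a point of $\Sone$. That class has square zero, so $\theta(\alpha)\theta(\alpha')=0$ and
\[
\theta(\alpha\alpha')=\theta(\alpha)(1\times\alpha')+(1\times\alpha)\theta(\alpha').
\]
As $\int_X$ is linear over the Chow ring of the second factor, the operators
\[
\textstyle\partial_i(\alpha):=\int_X(v_i\times1)\,\theta(\alpha),\qquad i\in I,
\]
are derivations of degree $-i$. They commute with extension of scalars from $\R$ to $F$. So they act on $M$, and the Leibniz rule holds for the action of $\Ch^*(G)$ on $M$. They satisfy
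\[
\partial_ia_i=1,\qquad\partial_ia_j=0\ \text{ for }j<i,\qquad\partial_i\mc{B}=0.
\]
The first equality follows by restricting to $e\in G$, which gives $\deg(v_i\cdot\phi^*a_i)$. The second holds for degree reasons. For the third, Lemma~\ref{lem:B}(1) shows that $\theta(b)$ is a sum of external products whose first factors have even degree, whereas $v_i$ has odd dimension.

\emph{Step 2: choice of a class.} Suppose that $M\ne0$. The graded subspace
\[
M':=\{\alpha\in M\mid\mc{B}^{>0}\alpha=0\}
\]
is non-zero, as it contains the top non-zero component of $M$. It is stable under the $\partial_i$ because $\partial_i\mc{B}=0$. Let $\alpha\in M'$ be a non-zero homogeneous element of the smallest possible degree $c$. Then $\partial_i\alpha=0$ for all $i\in I$.

\emph{Step 3: $c\le120$.} Applying the derivations one at a time, starting with $\partial_{29}$, we get
\[
\partial_3\partial_5\cdots\partial_{27}\partial_{29}\,(a_3a_5\cdots a_{27}a_{29}\,\alpha)=\alpha\ne0 .
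\]
So $M$ is non-zero in degree $c+128$, and $c\le120$.

\emph{Step 4: $c\ge121$.} For $v\in\Ch_j(G)$ put $R_v(\gamma):=\int_G(v\times1)\,\mu^*\gamma$. This operator has degree $-j$. It commutes with extension of scalars, so it acts on $M$, and $R_{[e]}$ is the identity. The second projection of $G\times G$ is the map $(g,g')\mapsto g^{-1}\cdot gg'$. Writing $\mu^*b_0=b_0\times1+\sum b'\times b''$ as in Lemma~\ref{lem:B}, we therefore have
\[
1\times b_0=(\iota^*b_0\times1)+\sum(\iota^*b'\times1)\cdot\mu^*b''.
\]
Multiply this by $(u\times1)\,\mu^*\tilde\alpha$, where $\tilde\alpha\in\Ch^*(G_F)$ represents $\alpha$, and apply $\int_G$. In $M$ we obtain
\[
b_0\cdot R_u(\alpha)=R_{u\cdot\iota^*b_0}(\alpha)+\sum R_{u\cdot\iota^*b'}(b''\alpha)=R_{[e]}(\alpha)=\alpha,
\]
because $b''\alpha=0$. So $R_u(\alpha)$ is a non-zero element of $M$ of degree $c-120$, and $c\ge121$. This contradicts Step 3.
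\end{proof}

\begin{proposition}\label{prop:E8integral}
For the compact group $G$ of type $\mr{E}_8$, the group $\CH^{>0}(G)\otimes\Z_{(2)}$ is killed by $2$.
\end{proposition}
\begin{proof}
In this proof Chow groups have coefficients in $\Z_{(2)}$. By Theorem~\ref{thm:E8} and (\ref{exp:split}), the map $\CH^*(G)\to\CH^*(G_F)$ is surjective for every $F$. Let $Y$ be the wonderful compactification, with boundary divisors $Y_1,\ldots,Y_8$. By Lemma~\ref{lem:fibration}(2), the class of the diagonal in $Y\times G$ has the form $\sum c'\times c''$. Hence $\gamma|_G=\sum\deg(\gamma c')\,c''$ for $\gamma\in\CH^*(Y)$, with the usual degree on $Y$. In particular, $\gamma_\CC=0$ implies $\gamma|_G=0$.

Let $m\le15$. By Lemma~\ref{lem:descent}, applied as in Proposition~\ref{prop:E8surj}, and by Nakayama's lemma, all classes in $\CH^m(Y_\CC)$ and in $\CH^{m-1}((Y_j)_\CC)$ are defined over $\R$. Suppose that $a\in\CH^m(G)$ and $a_\CC=0$. Extend $a$ to a class $\gamma$ on $Y$. Then $\gamma_\CC$ is a sum of classes coming from the $(Y_j)_\CC$. After subtracting real classes coming from the $Y_j$ we may assume that $\gamma_\CC=0$, and so $a=0$. Thus $\CH^m(G)\to\CH^m(G_\CC)$ is bijective for $m\le15$.

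By (\ref{exp:E8top}), the ring $\CH^*(G_\CC)$ is generated by elements of order $2$ in these degrees. So for every $a\in\CH^{>0}(G)$ there is a class $a'\in\CH^*(G)$ with $2a'=0$ and $a'_\CC=a_\CC$. Then $2a=\cor(a_\CC)=2a'=0$.
\end{proof}

\subsection{Simply connected compact groups: the answer}

The other exceptional groups are handled as subgroups of $\mr{E}_8$.

\begin{proposition}\label{prop:subgroup}
Let $H\le G$ be compact groups. Suppose that $G$ is constant and that $H^*(G(\R))\to H^*(H(\R))$ is surjective. Then $\Ch^*(G)\to\Ch^*(H_F)$ is surjective for every $F/\R$. In particular, $H$ is constant.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:duality}(2) there is an integral closed subvariety $Z\subseteq G$ of codimension $\dim H$ whose class restricts non-trivially to $H(\R)$. We have $\dim Z=\dim G/H$, so $Z_O\to O$ is finite \'etale for some dense open subset $O\subseteq G/H$. After translating $Z$ by a general real point, we may assume that $O$ contains the base point. Then $Z$ meets $H$ transversally, and $Z\cap H$ has odd degree.

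The multiplication map $\nu\colon Z_O\times H\to G_O$ is a base change of $Z_O\to O$, so it is finite \'etale. Let $\alpha\in\Ch^*(H_F)$. The restriction of $\nu_*(1\times\alpha)$ to $H_F$ is
\[
\sum_{z\in Z\cap H}\cor_{\R(z)/\R}(z\cdot\alpha)=\deg(Z\cap H)\,\alpha=\alpha,
\]
since translations act trivially by (\ref{exp:compact}). The class $\nu_*(1\times\alpha)$ extends from the open subset $(G_O)_F$ to $G_F$, and $G$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}(2)]
The group $G$ is a product of simple simply connected compact groups. These are constant by Theorem~\ref{thm:classical}, Theorem~\ref{thm:E8}, and Proposition~\ref{prop:subgroup} combined with (\ref{exp:E8top}). So $G$ is constant, and by Proposition~\ref{prop:duality} the map $\cl$ is an isomorphism of Hopf algebras.

The group $\CH^{>0}(G)$ has finite exponent by (\ref{exp:split}). Its $2$-primary part is killed by $2$. Indeed, for classical factors this is part of Theorem~\ref{thm:classical}, and for $\mr{E}_8$ it is Proposition~\ref{prop:E8integral}. It passes to the other exceptional groups and to products, because the surjections of Proposition~\ref{prop:subgroup} and Lemma~\ref{lem:fibration}(2) remain surjective with coefficients in $\Z_{(2)}$. So the $2$-primary part is $\Ch^{>0}(G)\cong H^{>0}(K)$.

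The odd part of $\CH^{>0}(G)$ is the subgroup of $\CH^{>0}(G_\CC)[\frac12]$ fixed by complex conjugation. Let $p$ be an odd prime. Conjugation acts trivially on $H^*(G(\CC),\FF_p)=H^*(K,\FF_p)$, and it multiplies the orientation of a normal bundle of complex rank $i$ by $(-1)^i$. By Kac's injectivity theorem it acts on $\CH^i(G_\CC)\otimes\FF_p$ by $(-1)^i$. For simply connected $G$ this group vanishes for odd $i$, see (\ref{exp:split}). An involution of a finite abelian $p$-group that is trivial modulo $p$ is trivial. So conjugation fixes all of $\CH^{>0}(G_\CC)[\frac12]$.
\end{proof}

\subsection{Algebraic classes on an arbitrary compact group}

Write $G=\tilde G/Z$, where $\tilde G$ is a product of circles and simple simply connected compact groups, and $Z$ is a finite central subgroup of $\tilde K:=\tilde G(\R)$. Then $K=\tilde K/Z$, and $\tilde G$ is constant. We identify a character $Z\to\Z/2$ with the class in $H^1(K)$ of the corresponding double cover. The next lemma matches the heights of such classes with sums of squares. Let $C$ be the group of central elements of order at most $2$ in $\tilde K$. For a field $E/\R$ we have $H^1(E,C)=C\otimes E^\times$.

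\begin{lemma}\label{lem:centre}
There are a basis $(z_\nu)$ of $C$, with dual basis $(\chi_\nu)$, and integers $s_\nu\ge1$ such that
\begin{enumerate}
\item $\chi_\nu^{2^{s_\nu}}=0$ in $H^*(\tilde K/C)$;
\item if $f\in E^\times$ is a sum of $2^{s_\nu}$ squares, then $z_\nu\otimes f$ has trivial image in $H^1(E,\tilde G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\tilde G$ is a circle or a simple group, and that $C\ne1$. Take the following elements.
\begin{center}
\def\arraystretch{1.3}
\begin{tabular}{l|l|l}
$\tilde G$ & $z_\nu$ & $s_\nu$\\ \hline
$\Sone=\UU(1)$ & $-1$ & $1$\\
$\SU(n)$, $n$ even & $-1$ & $v_2(2n)$\\
$\Sp(n)$ & $-1$ & $v_2(4n)$\\
$\Spin(n)$, $n\ge7$ & the generator $z$ of the kernel of $\Spin(n)\to\SO(n)$ & $\lceil\log_2n\rceil$\\
 & for $4\mid n$, also the image $z'$ of $-1\in\SU(n/2)$ & $v_2(n)$\\
$\mr{E}_7$ & the image of $-1$ under a principal $\SU(2)\to\mr{E}_7$ & $2$
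\end{tabular}
\end{center}

(1) The square of a character $\chi$ is the complex cycle class of an element of $\Ch^1((\tilde G/C)_\CC)$, namely of the first Chern class of the associated line bundle. So (1) follows from the heights recalled in (\ref{exp:split}), apart from two cases. For the circle it is obvious. For the character $\chi'$ dual to $z'$, the representation $\chi'^{\oplus n}$ of $C$ extends to the vector representation of $\Spin(n)$. Its associated bundle on $\tilde K/C$ is thus trivial, so $(1+\chi')^n=1$ and $\chi'^{2^{v_2(n)}}=0$.

(2) In the unitary and symplectic cases, the image of $-1\otimes f$ is the class of $fh$, where $h=\langle1,\ldots,1\rangle$. The trace form of $h$ is a multiple of the Pfister form $2^{s_\nu}\langle1\rangle$, which represents $f$. So $fh\cong h$ by Jacobson's theorem. Here we use that $H^1(E,\SU(n))\to H^1(E,\UU(n))$ has trivial kernel, the determinant being split surjective. The cases of $z'$ and $\mr{E}_7$ follow from that of $\SU(n)$. For $z$, the element $f$ is a spinor norm by Lemma~\ref{lem:Pfister}(1).
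\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}(1)]
Let $J(K)\subseteq H^*(K)$ be the annihilator of the algebraic homology classes. By Poincar\'e duality we need $J(K)=0$. By (\ref{exp:cl}), pullback along a finite cover $K'\to K$ maps $J(K)$ into $J(K')$. We use induction on $|Z|$. For $Z=1$ the claim is Proposition~\ref{prop:duality}(2).

Suppose that $\xi\in J(K)$ is non-zero and homogeneous of the least possible degree. In lower degrees all homology is algebraic, and Pontryagin products of algebraic classes are algebraic. So $\xi$ vanishes on decomposable homology classes, that is, $\xi$ is primitive. By induction, $\xi$ pulls back to zero on $\tilde K/Z'$ for every proper subgroup $Z'<Z$. Pullback along a cover of odd degree is injective, so $Z$ is a $2$-group.

Suppose that $Z$ surjects onto $\Z/4$, and let $\chi$ be the induced character with values in $\Z/2$. Then $\chi^2=0$. By the Gysin sequence, $\xi$ lies in the ideal $(\chi)$, and (\ref{exp:Hopf}) gives $\xi=\chi$. But $H_1(K)$ is spanned by circle subgroups, which are algebraic. This is a contradiction. Hence $Z\subseteq C$.

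We claim that the kernel of $H^*(K)\to H^*(\tilde K)$ is the ideal generated by the characters of $Z$. Take a character $\chi\ne0$ and put $K':=\tilde K/\ker\chi$. By the Gysin sequence, $H^*(K)/(\chi)$ is a Hopf subalgebra of $H^*(K')$, so $H^*(K')$ is free over it. The claim for $K$ thus follows from the claim for $K'$ by faithful flatness, and we conclude by induction.

By (\ref{exp:Hopf}), the class $\xi$ now lies in the Hopf subalgebra generated by the characters. By Borel's theorem this subalgebra is a tensor product of truncated polynomial algebras on characters. Its homogeneous primitive elements are powers of characters with exponent a power of $2$. So $\xi=\chi^N$ for a character $\chi$ of $Z$ and some $N=2^j$.

Let $C'\subseteq C$ be spanned by the $z_\nu$ with $s_\nu>j$. If $\chi$ vanished on $Z\cap C'$, it would be the restriction of a sum of characters $\chi_\nu$ with $s_\nu\le j$, and Lemma~\ref{lem:centre}(1) would give $\chi^N=0$. So there is an element $z\in Z\cap C'$ with $\chi(z)=1$. Put
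\[
E:=\R(\PP^N)=\R(t_1,\ldots,t_N),\qquad f:=1+t_1^2+\ldots+t_N^2 .
\]
The kernel of $H^1(E,C)\to H^1(E,\tilde G)$ is a subgroup, being the image of $(\tilde G/C)(E)$. It contains $z\otimes f$ by Lemma~\ref{lem:centre}(2). Hence $z\otimes f\in H^1(E,Z)$ is the image of a point of $G(E)$. This point is a rational map $\PP^N\dashrightarrow G$ that pulls the double cover $\chi$ back to $E(\sqrt f)$.

Let $O\subset\PP^N$ be the complement of the quadric $\sum t_i^2=0$. Resolve the singularities of the closure of the graph in $\PP^N\times\bar G$, where $\bar G$ is an even compactification, and keep the part lying over $O\times G$. We obtain a smooth variety $W$ with compact real locus, a birational morphism $\rho\colon W\to O$ and a morphism $g\colon W\to G$. The pullback of $\chi$ along $g$ and the pullback along $\rho$ of the cover of $O$ by the unit sphere are \'etale double covers of $W$. They agree generically, so they agree. The map $W(\R)\to\PP^N(\R)$ has degree one modulo $2$, and therefore
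\[
\langle\chi^N,g_*[W(\R)]\rangle=1 .
\]
The class $g_*[W(\R)]$ is algebraic, which contradicts $\xi\in J(K)$.
\end{proof}

\begin{remark}\label{rem:PU4}
The map $\cl$ is not injective for $G=\mr{PU}(4)\times\mr{PU}(4)$. Let $y$ generate $\Pic(\mr{PGL}_4)=\Z/4$. By the K\"unneth formula, $y\times y$ generates a direct summand of order $4$ in $\CH^2(G_\CC)$, and it is fixed by conjugation. The class $\gamma:=\cor(y\times y)$ satisfies $\cl\gamma=0$ and $\gamma_\CC=2(y\times y)$. If $\gamma=2\delta$, then $\delta_\CC$ contains $y\times y$ with an odd coefficient, so $\cl(\delta)^2$ has a non-zero component in $H^2\otimes H^2$. This is impossible, because the generator of $H^1(\mr{PU}(4))$ lifts to $\Z/4$ and so has square zero. Hence $\gamma\ne0$ in $\Ch^2(G)$.
\end{remark}

\appendix
\section{Recollection on cycle maps and Lie groups}\label{sec:appendix}

\subsection{Cycles on real varieties}

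\begin{expos}\label{exp:cl}
For smooth real varieties $X$ the map $\cl\colon\Ch^*(X)\to H^*(X(\R))$ is a ring homomorphism compatible with pullbacks and proper pushforwards. If $\cl_\CC$ denotes the complex cycle class modulo $2$, then
\[
\cl_\CC(a_\CC)|_{X(\R)}=\cl(a)^2 .
\]
See \cite{BH61} and \cite[\S1.6]{BW20}. Suppose that $X(\R)$ is compact. Classes in the image of $\cl$, and their Poincar\'e duals, are called \emph{algebraic}. Algebraic homology classes are preserved by pushforward along morphisms of such varieties \cite[\S11.3]{BCR98}. Algebraic cohomology classes are stable under Steenrod squares. This follows from resolution of singularities and the Wu formula, since $\cl$ takes Chern classes to Stiefel--Whitney classes.
\end{expos}

\begin{expos}\label{exp:Weil}
Let $W$ be a smooth real variety. Karpenko's Weil transfer \cite{Ka00} is a multiplicative map $\CH^i(W_\CC)\to\CH^{2i}(R_{\CC/\R}W_\CC)$ that commutes with pullbacks. It sends a cycle $a$ to the real cycle whose complexification is $a\times\bar a$, so it is additive modulo the image of $\cor$. We denote by $\mc{N}$ its composite with the restriction to $W\subseteq R_{\CC/\R}W_\CC$. The real locus of $R_{\CC/\R}Z$ is $Z(\CC)$, and hence $\cl\mc{N}(a)=\cl_\CC(a)|_{W(\R)}$.
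\end{expos}

\begin{expos}\label{exp:compact}
Let $G$ be a compact group. Then $G(\R)$ is connected and Zariski dense, and it is a deformation retract of $G(\CC)$. Every real point lies in a torus isomorphic to $\Sone^r$, and $G(\CC)$ is generated by one-parameter subgroups. So real and complex points are joined to $e$, over their fields of definition, by chains of open subsets of affine lines. Consequently, translations by such points act trivially on Chow groups after any extension of scalars, and $\Ch_0(G)$ is spanned by $[e]$.
\end{expos}

\subsection{Hopf algebras and split groups}

\begin{expos}\label{exp:Hopf}
Let $A$ be a finite-dimensional connected graded commutative Hopf algebra over $\FF_2$. By Borel's theorem, $A$ is isomorphic as an algebra to a tensor product of algebras $\FF_2[x]/(x^{2^l})$. If $P\subseteq A$ is a Hopf subalgebra, then $A$ is free over $P$, and every primitive element of the ideal $P^{>0}A$ lies in $P$. See \cite[\S\S3, 4 and 7]{MM65}.
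\end{expos}

\begin{expos}\label{exp:split}
The Chow ring of a split semisimple group does not depend on the field, satisfies the K\"unneth formula, and is finite in positive degrees \cite{Gr58}. By a transfer argument, $\CH^{>0}(G_F)$ has finite exponent for every semisimple compact group $G$ and every $F/\R$. So a homomorphism into this group that is surjective modulo $2$ is surjective after tensoring with $\Z_{(2)}$.

Kac \cite{Kac85} proved that $\CH^i(G_\CC)\otimes\FF_p\to H^{2i}(G(\CC),\FF_p)$ is injective. We use two consequences of his table, which is reproduced in \cite{AG24}. First, if $G$ is simply connected and $p$ is odd, all generators of $\CH^*(G_\CC)\otimes\FF_p$ have even degree. Second, every class $y\in\Ch^1$ satisfies $y^{2^l}=0$, where
\begin{itemize}\itemsep0pt
\item $l=v_2(n)$ for $\mr{SL}_n/\mu_2$, and $l=v_2(2n)$ for $\Sp_{2n}/\mu_2$;
\item $l=\lceil\log_2n\rceil-1$ for $\SO_n$ and its adjoint group;
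\item $l=1$ for the adjoint group of type $\mr{E}_7$.
\end{itemize}
\end{expos}

\subsection{The compact group of type $\mr{E}_8$}

Here $G$ is the compact group of type $\mr{E}_8$ and $K=G(\R)$.

\begin{expos}\label{exp:E8top}
By Araki and Shikata \cite{AS61}, see also \cite[Chapter~VII]{MT91},
\[
H^*(K)=\FF_2[x_3,x_5,x_9,x_{15}]/(x_3^{16},x_5^8,x_9^4,x_{15}^4)\otimes\Lambda(x_{17},x_{23},x_{27},x_{29}).
\]
This ring is generated by $x_3$ and $x_{15}$ under products and Steenrod squares. For the chain of simply connected compact Lie groups $\mr{G}_2\subset\mr{F}_4\subset\mr{E}_6\subset\mr{E}_7\subset\mr{E}_8$, all restriction maps on $H^*$ are surjective.

By \cite[Theorem~1.1]{KN07},
\[
\CH^*(G_\CC)\otimes\Z_{(2)}=\Z_{(2)}[y_3,y_5,y_9,y_{15}]/(2y_3,2y_5,2y_9,2y_{15},y_3^8,y_5^4,y_9^2,y_{15}^2).
\]
Modulo $2$ this is in \cite{Kac85}. The integral statement is needed only for Proposition~\ref{prop:E8integral}.

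Let $\lambda$ be a coroot. Its Weyl orbit spans the cocharacter lattice, so $\lambda$ is a generating circle in the sense of Bott. His theorem \cite[Theorem~1]{Bo58} says that the Pontryagin ring of $\Omega K$ is generated by the image of the homology of $K/Z_K(\lambda)$ under the map $g\mapsto(t\mapsto g\lambda(t)g^{-1}\lambda(t)^{-1})$. The homology of $K/T(\R)$ surjects onto that of $K/Z_K(\lambda)$, so the same holds for $K/T(\R)$.
\end{expos}

\begin{expos}\label{exp:E8arith}
Let $E/\R$ be a field extension. The group $G_E$ is split in each of the following cases.
\begin{enumerate}\itemsep0pt
\item The sum of $32$ squares is hyperbolic over $E$.
\item The group $G_E$ is isotropic.
\end{enumerate}
The first case is due to Rost; see \cite{GS10} and the introduction of \cite{Se16}. The second is a standard consequence of the vanishing of the Rost invariant of $G$ \cite{GS10}. Namely, the class of an isotropic form comes from a torsor under the derived group of a proper Levi subgroup of the split group. That group has Dynkin index one, and it is a product of special linear groups and at most one simply connected group of type $\mr{D}_4,\ldots,\mr{D}_7$, $\mr{E}_6$ or $\mr{E}_7$. For these the Rost invariant has trivial kernel, by the Arason--Pfister Hauptsatz and by \cite{Ga01}.
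\end{expos}

\begin{expos}\label{exp:wonderful}
Twisting the wonderful compactification of the split group \cite[\S6.1]{BK05} by conjugation gives a smooth projective compactification $Y$ of $G$. Its boundary is a union of smooth geometrically connected divisors $Y_1,\ldots,Y_8$, each of which maps to a variety of proper parabolic subgroups of $G$. So $G$ is isotropic at every boundary point. Over a field splitting $G$, a split torus acts on $Y$ and the $Y_j$ with finitely many fixed points, all rational. Over such a field their motives are therefore sums of Tate motives \cite[\S\S5--6]{KM18}.
\end{expos}

\end{document}
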